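# On Coloring Arbitrary Graphs After Random Planting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the hosted coloring model of David and Feige. An adversary picks an $n$-vertex host graph, every vertex receives one of $k$ colors at random, and the monochromatic edges are deleted. For every fixed $k$ and every host, we color the resulting graph with $n^{o(1)}$ colors in polynomial time. The best previous bound for arbitrary hosts was the worst-case one, $O(n^{0.1537})$ for $k=3$. If the host has minimum degree $d\ge e^{C\sqrt{\ln n}}$ and spectral gap at least $d^{-\gamma}$, we use only $k$ colors. This answers a question of David and Feige: anti-geometric hosts can be 3-colored at every polynomial degree, whereas earlier algorithms needed degree above $n^{0.29}$. The proofs adapt an argument of Agrimonti, Bressan and d'Orsi for planted cliques, which shows that a host cannot hide the statistical effect of a random planting at all scales at once.

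## 1 Introduction

Coloring a graph that is promised to be $k$-colorable is a stubborn problem already for $k=3$. A recent preprint shows that it is NP-hard with any constant number of colors [FMW26]. Four decades of algorithms, from [Wig83] through [KMS98] to [KTY24, BHL26], have lowered the number of colors from $O(\sqrt n)$ to the current $O(n^{0.1537})$ [DKYY26].

Random instances are much easier. A coloring planted in an Erdős–Rényi graph of large constant degree can be found by a spectral algorithm [AK97], which extends earlier work on denser graphs [BS95]. David and Feige [DF16] asked which part of the randomness is responsible. In their *hosted coloring* framework, the graph and the planted coloring are chosen separately. They showed that a random coloring suffices when the host is a regular two-sided expander. Buhai, Hua, Steurer and Vári-Kakas [BHSV25] extended this to regular one-sided expanders.

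| Host | Colors | Reference |
|---|---|---|
| random, large constant degree | $3$ | [AK97] |
| regular two-sided expander | $3$ | [DF16] |
| regular one-sided expander | $3$ | [BHSV25] |
| anti-geometric, degree above $n^{0.29}$ | $3$ | [Dav12] |
| arbitrary (worst-case algorithm) | $O(n^{0.1537})$ | [DKYY26] |

*Table 1: Previous polynomial-time guarantees for a randomly planted 3-coloring.*

The spectral algorithms rely on the host having few eigenvalues that compete with the planted ones. The *anti-geometric* graphs of Feige, Langberg and Schechtman [FLS04] violate this. Their vertices are $n$ uniform points on the unit sphere of $\mathbb R^m$, and two points are adjacent when their inner product is at most $-1/2$. These hosts are vector 3-colorable before anything is planted. David [Dav12] 3-colored them, after planting, when the average degree is above $n^{0.29}$. David and Feige [DF16, §1.3] ask whether lower degrees can be handled.

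For cliques, Agrimonti, Bressan and d'Orsi [ABD25] showed that random planting helps even in a host with no expansion, provided its maximum degree is bounded away from $n$. We carry their idea over to coloring, and need no assumption on the host.

### 1.1 Results

**Definition 1.1 (Randomly planted coloring).** Fix $k\ge3$ and a graph $G$. Draw $\sigma:V(G)\to[k]$ uniformly at random. The graph $\hat G$ is obtained from $G$ by deleting every edge $uv$ with $\sigma_u=\sigma_v$. The algorithm sees only $\hat G$.

Throughout, *with high probability* (w.h.p.) means with probability $1-n^{-\omega(1)}$. Our results therefore also hold when $\sigma$ is conditioned to be balanced, as in [DF16].

**Theorem 1.2.** *For every fixed $k$ there is a randomized polynomial-time algorithm that, for every $n$-vertex graph $G$, w.h.p. properly colors $\hat G$ with*
$$\exp\!\big(O\big((\ln n)^{2/3}(\ln\ln n)^{1/3}\big)\big)=n^{o(1)}$$
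*colors.*

The host may be irregular and disconnected, and it may have many $k$-colorings of its own. With a little connectivity, $k$ colors suffice.

**Theorem 1.3.** *For every fixed $k$ there are $C,\gamma>0$ and a randomized polynomial-time algorithm with the following guarantee. If $G$ has minimum degree $d\ge e^{C\sqrt{\ln n}}$ and its normalized Laplacian has spectral gap at least $d^{-\gamma}$, then w.h.p. the algorithm properly $k$-colors $\hat G$.*

Here the second eigenvalue may tend to $1$, and the number of large eigenvalues is unrestricted. On the other hand, the results of [DF16] reach constant degree, and ours does not.

**Corollary 1.4.** *There is a constant $C$ such that, if $G$ is an anti-geometric graph with $m\ge 3$ and expected degree at least $e^{C\sqrt{\ln n}}$, then for $k=3$ the graph $\hat G$ can be 3-colored in polynomial time w.h.p. This covers degree $n^{\delta}$ for every $\delta>0$.*

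We do not know whether the degree can be made polylogarithmic, or whether polylogarithmically many colors suffice in Theorem 1.2. We have not optimized any constant.

## 2 Techniques

The argument of [ABD25] has two parts. First, planting multiplies the non-degree of a planted vertex by a known factor, whatever the host is. Second, the host can mask this shift at one scale only by having many more vertices at the next scale. With $n$ vertices it cannot do so at every scale, so some scale *bulges* and exposes the clique.

A planted coloring changes all degrees by the same factor, so we apply both parts to walks. Every weighted neighborhood splits evenly among the colors. Hence the walk on $\hat G$ behaves like the product of the walk on $G$ and the walk on the complete graph $K_k$. After $t$ steps the colors have correlation $\rho^t$, where $\rho=-1/(k-1)$. These correlations are our geometric scales.

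We write a semidefinite program whose solutions must imitate this product structure. If a solution is spread over many dimensions, its inner products after $t$ steps concentrate at $\rho^t$. They then distinguish walks of length $t$ from walks of length $t+2$, which forces the entropy of the walk to grow at every scale. Entropy is at most $\ln n$, so this is impossible. The most spread-out solution therefore correlates with $\sigma$, and rounding it recovers almost all of $\sigma$ on a well-connected piece. Two rounds of sampling then remove the remaining errors.

For an arbitrary host we cut the graph into pieces and recurse on the cut edges. The danger is that the cuts depend on $\sigma$, so that the remaining instance is no longer randomly planted. We compute the cuts on a small sample and extend them to the other vertices by a noisy rule that barely depends on their colors.

**Remark 2.1.** Several tools are borrowed.

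- Vector colorings are from [KMS98].
- Uncoloring suspect vertices and then recoloring them is from [AK97, DF16].
- The entropy inequality in Lemma 4.4 is a form of the one in [BDKY15].
- Minimizing a Frobenius norm to force correlation with a hidden solution comes from list-decodable regression [KKK19, RY20].
- Our rounding is the random contraction of Jennrich's tensor algorithm [Har70].
- The noisy rule is the exponential mechanism [MT07], used to control adaptivity in the spirit of [DFH+15].

## 3 Preliminaries

Hidden constants depend only on $k$. The number $n$ is large and bounds the order of every graph considered. Functions may be vector-valued, and operators act on them coordinatewise. We ignore the exponentially small errors made in solving convex programs and computing eigenvectors.

A random coloring is *$\varepsilon$-biased* if the $\sigma_v$ are independent and each color has probability $(1\pm\varepsilon)/k$.

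Suppose each vertex of a graph has a polynomially bounded volume $\operatorname{vol}(v)\ge\max(1,\deg v)$. A set $P$ is a *$\phi$-expander* if, for every $f$,
$$\sum_{uv\in E(P)}\|f_u-f_v\|^2\ \ge\ \phi\,\min_x\sum_{v\in P}\operatorname{vol}(v)\|f_v-x\|^2 .$$
In particular, for $S\subseteq P$,
$$e(S,P\setminus S)\ge\phi\operatorname{vol}(S)\operatorname{vol}(P\setminus S)/\operatorname{vol}(P).\tag{3.1}$$

**Lemma 3.1.** *(i) In polynomial time one can partition $V$ into $\phi$-expanders while cutting $O(\sqrt\phi\ln n)\operatorname{vol}(V)$ edges. (ii) If a labeling cuts $x$ edges inside a $\phi$-expander $P$, then one label covers all but $2x/\phi$ of the volume of $P$.*

*Proof.* Part (i) is recursive spectral partitioning [KVV04]. By Cheeger's inequality, a set that is not a $\phi$-expander has an efficiently computable cut of conductance at most $\sqrt{2\phi}$. Charge each such cut to its smaller side. For (ii), apply the definition to the function sending each vertex to the standard basis vector of its label. ∎

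The *closure* $\operatorname{cl}(B)$ is the smallest superset of $B$ in which every outside vertex has fewer than $\ln^2n$ neighbors. *Forcing* extends a partial coloring of $\hat G$ by repeating one rule: an uncolored vertex that sees exactly $k-1$ colors gets the remaining one. If the partial coloring agrees with $\sigma$, forcing makes no mistakes.

**Lemma 3.2.** *Let $B$ be fixed and let $\sigma$ be $\frac12$-biased. W.h.p., forcing from $\sigma|_B$ colors all of $\operatorname{cl}(B)$.*

*Proof.* Order $\operatorname{cl}(B)\setminus B$ so that each vertex has at least $\ln^2n$ neighbors in $G$ that are earlier or in $B$. W.h.p. every color appears among these neighbors, for every vertex. ∎

## 4 Degree statistics and densification

Fix polynomially bounded parameters satisfying
$$e^{C_0\sqrt{\ln n}}\le\lambda\le n,\qquad p\le1/\lambda,\qquad\varepsilon\le p^{100},\qquad D_0\ge\varepsilon^{-10},\qquad D\ge D_0^2,$$
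where $C_0$ is a large constant. Let $G=(V,E)$ have at least $D_0$ vertices, with degrees $d_v$, and let $\sigma$ be $\varepsilon$-biased. Put $\rho=-1/(k-1)$ and $\kappa=(k-1)/k$.

**The host.** Let $\operatorname{vol}(v)=d_v+D$ and $\Phi=\operatorname{vol}(V)$. Let $w_v=d_v+D_0$ and $\pi_v=w_v/\Phi$. The operator
$$Af(v)=\frac1{w_v}\sum_{u\sim v}f(u)$$
is a self-adjoint contraction on $L^2(\pi)$. It describes a walk that is killed at $v$ with probability $D_0/w_v$. The $\pi$-weighted sum of these probabilities is at most $D_0/D$.

**The sample.** Let $U$ contain each vertex independently with probability $p$, and let $\Gamma=\hat G[U]$. For $v\in V$, let $\hat d_v$ count the $\hat G$-neighbors of $v$ in $U$. Put $\hat w_v=\hat d_v+p\kappa D_0$ and
$$Kf(v)=\frac1{\hat w_v}\sum_{u\in U:\ uv\in E(\hat G)}f(u).$$
In $\Gamma$ we use the volumes $\hat d_v+p\kappa D$, with total $\hat\Phi$, and the measure $\nu_v=\hat w_v/\hat\Phi$. Then $K$ is a self-adjoint contraction on $L^2(U,\nu)$, and the algorithm can compute it. Finally, put
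$$\zeta_c(v)=\tfrac kp\,\mathbf 1[v\in U,\ \sigma_v=c],\qquad\zeta=\mathbf 1_U/p .$$

**Lemma 4.1.** *Fix polynomially many functions $f:V\to\mathbb R$ bounded by $O(1)$, including $f=1$. W.h.p., for all of them and all $c\in[k]$:*

*(a) $A(\zeta_cf)(v)=Af(v)\pm O(\varepsilon)$ for every $v$;*

*(b) $\sum_v\operatorname{vol}(v)\zeta_c(v)f(v)=\sum_v\operatorname{vol}(v)f(v)\pm O(\varepsilon)\Phi$;*

*(c) $\|A\zeta_cA-A^2\|=O(\varepsilon)$.*

*Proof.* The $\zeta_c(v)$ are independent, lie in $[0,k/p]$, and have mean $1\pm\varepsilon$. In (a) the weights are $1/w_v$, and in (b) they are $\operatorname{vol}(v)/\Phi$. In both cases they sum to at most $1$ and are at most $2/D_0$, so Hoeffding's inequality applies.

For (c), write $A\zeta_cA=\sum_v\zeta_c(v)\,A\mathbf 1_vA$. The operators $A\mathbf 1_vA$ are positive semidefinite and sum to $A^2\preceq I$. Each has trace $\sum_{u\sim v}1/(w_uw_v)\le1/D_0$. Apply Lemma A.1 with $B,W=O(1/(pD_0))$. ∎

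We assume these events from now on. They give $\hat w_v=(1\pm O(\varepsilon))p\kappa w_v$, and $\nu_v=(1\pm O(\varepsilon))\pi_v/p$ on $U$.

**The product structure.** Consider functions on $V\times[k]$, with $\pi$ times the uniform measure. Let $M$ be the walk on $K_k$, whose eigenvalues are $1$ and $\rho$. Put $\mathbf A=A\otimes I$ and $\mathbf K=A\otimes M$. Define the restriction $RF(v)=F(v,\sigma_v)$, a function in $L^2(U,\pi/p)$. Its adjoint is $R^*f(v,c)=\zeta_c(v)f(v)$, and $\|R\|\le\sqrt{k/p}$.

The operator $R\mathbf KR^*$ is $K$ with $\hat w_v$ replaced by $p\kappa w_v$. Together with Lemma 4.1(c), this gives
$$\|K-R\mathbf KR^*\|=O(\varepsilon),\qquad\|\mathbf AR^*R\mathbf A-\mathbf A^2\|=O(\varepsilon).\tag{4.1}$$
In particular $\|\mathbf KR^*\|=O(1)$. Moreover, whenever $F=\mathbf AF'$,
$$\|KRF-R\mathbf KF\|=O(\varepsilon/\sqrt p)\|F'\|,\qquad\|RF\|^2=\|F\|^2\pm O(\varepsilon)\|F'\|^2.\tag{4.2}$$
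These are operator bounds, so they apply to functions that depend on $\sigma$.

**Lemma 4.2 (Lifting).** *Let $z\in\{1,\rho\}$, let $f$ be a function on $U$, and let $\delta=\|(K-z)f\|+\varepsilon^{1/3}\|f\|$. Write $F=z^{-1}\mathbf KR^*f=h+a$, where*
$$h(v)=z^{-1}A(\zeta f)(v),\qquad a(v,c)=\tfrac\rho z\big(A(\zeta_cf)(v)-A(\zeta f)(v)\big).$$
*Then $\|f-RF\|$, $\|(A-z)h\|$ and $\|(\rho\mathbf A-z)a\|$ are all $O(\delta)$.*

*Proof.* The first bound follows from (4.1). Using (4.1) again,
$$\mathbf KF=z^{-1}\mathbf K^2R^*f=\mathbf KR^*RF+O(\delta)=\mathbf KR^*f+O(\delta)=zF+O(\delta).$$
The function $h$ does not depend on $c$, and $a$ has mean zero over $c$. These two kinds of function are orthogonal, and $\mathbf K$ acts on them as $A$ and $\rho\mathbf A$ respectively. ∎

The case $z=1$ transfers cuts from the sample to the host.

**Lemma 4.3 (Transfer).** *Let $\ell$ be any labeling of $U$ that cuts at most $\eta\hat\Phi$ edges of $\Gamma$, where $\eta\ge p$. Let $f(v)$ be the basis vector of $\ell(v)$, and let $h=A(\zeta f)$. For $v\in V$, let $\ell^*(v)$ index a largest coordinate of $h(v)$, and let $f^*(v)$ be its basis vector. Then:*

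*(i) $\|f-h\|_\nu$, $\|h-f^*\|_\pi$ and $\|Af^*-f^*\|_\pi$ are $O(\eta^{1/4})$;*

*(ii) $\ell^*$ cuts $O(\eta^{1/4})\Phi$ edges of $G$;*

*(iii) $\pi(\ell^*=j)=\nu(\ell=j)\pm O(\eta^{1/4})$ for every label $j$.*

*Proof.* We have $\|(K-1)f\|^2=O(\eta)$, so Lemma 4.2 applies with $z=1$ and $\delta=O(\sqrt\eta)$. Since $\|\rho\mathbf A\|\le1/2$, it gives $\|a\|=O(\delta)$. By (4.2), $\|Ra\|=O(\delta)$ too. Hence $\|f-h\|_\nu=O(\delta)$, and (4.2) gives $\|h\|_\pi^2\ge\pi(V)-O(\delta)$.

The coordinates of $h(v)$ are nonnegative and sum to at most $1+O(\varepsilon)$. Therefore
$$\|h(v)-f^*(v)\|^2\le1-\|h(v)\|^2+O(\varepsilon).$$
Summing gives $\|h-f^*\|^2_\pi=O(\delta)$. Since $\|Ah-h\|=O(\delta)$, (i) follows.

The number of edges cut by $\ell^*$ is at most $\Phi\langle f^*,f^*-Af^*\rangle$, which gives (ii). For (iii), self-adjointness of $A$ gives $\sum_v\pi_vh_j(v)=\nu(\ell=j)\pm O(\varepsilon)$. ∎

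The next statement plays the role of the bulging-set lemma of [ABD25].

**Lemma 4.4 (A good scale exists).** *Let $v_0,v_1,\dots$ be a stationary reversible Markov chain on at most $n$ states, and let $P_t$ be the law of $(v_0,v_t)$. For every $T$ there is $t\in[T]$ with $\mathrm{KL}(P_t\,\|\,P_{t+2})\le(\ln n)/T$.*

*Proof.* Let $H_t=H(v_t\mid v_0)\in[0,\ln n]$. Then $H_{t+1}-H_t=I(v_1;v_{t+1}\mid v_0)$. This is the divergence between the law of $(v_0,v_1,v_{t+1})$ and the law in which $v_1$ and $v_{t+1}$ are independent given $v_0$. Forgetting $v_0$ turns the first law into $P_t$ and, by reversibility, the second into $P_{t+2}$. So $H_{t+1}-H_t\ge\mathrm{KL}(P_t\|P_{t+2})$. Sum over $t$. ∎

**Lemma 4.5 (Densification Lemma).** *There are constants $C_1,\gamma_1>0$ and a randomized polynomial-time algorithm with the following guarantee. Let $p\le\phi_0\le\lambda^{-C_1}$. Let $Q$ be any $\phi_0$-expander of $\Gamma$ with $\nu(Q)\ge1/(2\lambda)$ and with at most $\phi_0^{1/3}\hat\Phi$ edges leaving it. Given $\Gamma$ and $Q$, the algorithm outputs a list of colorings of $Q$. W.h.p. one of them differs from $\sigma$ on a set of $\nu$-measure at most $\phi_0^{\gamma_1}$.*

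*Proof.* Let $\mu$ be $\nu$ conditioned on $Q$. Call a quantity *small* if it is $O(\phi_0^\alpha\lambda^\beta)$ for constants $\alpha>0$ and $\beta$. We write $\approx$ for equality up to a small error, measured in $L^2(\mu)$ for functions. Only finitely many pairs $(\alpha,\beta)$ occur. So for large $C_1$, every small quantity is at most $\phi_0^{\gamma_1}\le\lambda^{-10}$.

Let $K_Q$ be the chain on $Q$ that follows $K$ but stays put instead of leaving $Q$ or being killed. It is reversible with respect to $\mu$. Started from $\mu$, it deviates from $K$ in one step with small probability. We use two facts about functions $F$ on $U$ bounded by $O(1)$.

- **(F1)** If $\|(K-1)F\|=O(\varepsilon^{1/4})$, then $F\approx\mathbb E_\mu F$. Indeed, $\hat\Phi\langle F,(I-K)F\rangle\ge\sum_{uv\in E(Q)}\|F_u-F_v\|^2$, and $Q$ is an expander.
- **(F2)** If $KF\approx zF$ with $z\in\{\rho,\rho^2\}$, then $\mathbb E_\mu F\approx0$. Indeed, $\mathbb E_\mu KF\approx\mathbb E_\mu F$.

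**The program.** Let $q(z)=(z-1)(z-\rho)(z-\rho^2)$. Find unit vectors $(g_v)_{v\in U}$, with Gram matrix $X$, that minimize $\mathbb E_{u,v\sim\mu}X(u,v)^2$ subject to:

1. $X(u,v)=\rho$ for every edge $uv$ of $\Gamma$;
2. $\|(K-\rho)g\|^2\le\varepsilon$;
3. $\|q(K)(fg)\|^2\le p^{-2}\|(K-\rho)f\|^2+\sqrt\varepsilon\,\|f\|^2$ for all $f:U\to\mathbb R$.

Constraint 3 is a linear matrix inequality in $X$, so the program is convex and solvable in polynomial time.

**Step 1: the planted solution is feasible.** Let $\chi_1,\dots,\chi_k$ be unit vectors with pairwise inner products $\rho$, so that they sum to zero. Take $g_v=\chi_{\sigma_v}$, with Gram matrix $X^0$. Constraint 1 is clear. By Lemma 4.1(a), $Kg(v)=\rho(d_v/w_v)g_v+O(\varepsilon)$, which gives constraint 2.

For constraint 3, lift $f$ to $F=h+a$ using Lemma 4.2 with $z=\rho$. Regard $\chi$ as a function of the color. Since $\chi$ has mean zero,
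$$\mathbf K(h\chi)=\rho(Ah)\chi=\rho^2h\chi+O(\delta).$$
Also $\mathbf A(a\chi)=a\chi+O(\delta)$ and $(M-1)(M-\rho)=0$. Hence $\|q(\mathbf K)(F\chi)\|=O(\delta)$.

Now $fg=R(F\chi)+O(\delta)$, and $F\chi=\mathbf AF'$ with $\|F'\|=O(\|f\|/\sqrt p)$. By (4.2), $\|q(K)(fg)\|=O(\delta/\sqrt p)$. This implies constraint 3.

**Step 2: every feasible $X$ has $\mathbb E_{\mu\times\mu}X^2\ge1/\lambda$.** Let $\Psi=g\otimes g$. Sum constraint 3 over the coordinates $f$ of $g$ and use constraint 2. This gives $\|q(K)\Psi\|=O(\varepsilon^{1/4})$.

Let $(z_1,z_2,z_3)=(1,\rho,\rho^2)$. By Lagrange interpolation, $\Psi=\Psi_1+\Psi_2+\Psi_3$, where $\Psi_i$ is a fixed quadratic in $K$ applied to $\Psi$, and $\|(K-z_i)\Psi_i\|=O(\varepsilon^{1/4})$. Put $b_i=\mathbb E_\mu\langle\Psi,\Psi_i\rangle$. By (F1) and (F2),
$$b_1\approx\|\mathbb E_\mu\Psi\|^2=\mathbb E_{\mu\times\mu}X^2 .$$

Let $P_t$ be as in Lemma 4.4 for the chain $K_Q$. For $t=O(\ln\lambda)$,
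$$\mathbb E_{P_t}X\approx\rho^t,\qquad\mathbb E_{P_t}X^2\approx b_1+\rho^tb_2+\rho^{2t}b_3 .$$
At $t=0$ the second moment is $1$. At $t=1$ it is $\approx\rho^2$, by constraint 1. Solving these two equations gives $b_2\approx(k-2)b_1$ and $b_3\approx1-(k-1)b_1$.

Suppose that $\mathbb E_{\mu\times\mu}X^2<1/\lambda$. It follows that $\mathbb E_{P_t}(X-\rho^t)^2=O(1/\lambda)$.

Let $T=\Theta(\ln\lambda)$ be the largest integer with $\rho^{2T}\ge\lambda^{-1/4}$. For $t\le T$, let $\mathcal E_t$ be the event $|X-\rho^t|\le|\rho|^t/4$. Since $|\rho^t-\rho^{t+2}|\ge\frac34|\rho|^t$, Chebyshev's inequality gives $P_t(\mathcal E_t)=1-o(1)$ and $P_{t+2}(\mathcal E_t)\le\lambda^{-1/2}$. Therefore, for every $t\in[T]$,
$$\mathrm{KL}(P_t\|P_{t+2})\ge P_t(\mathcal E_t)\ln\frac1{P_{t+2}(\mathcal E_t)}-\ln2\ge\frac{\ln\lambda}4 .$$
For large $C_0$ this contradicts Lemma 4.4.

From now on $X$ is the minimizer. First-order optimality in the direction of $X^0$ gives
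$$\mathbb E_{\mu\times\mu}[XX^0]\ge\mathbb E_{\mu\times\mu}X^2\ge1/\lambda.\tag{4.3}$$

**Step 3: functions of $\sigma$ are near-eigenfunctions of $X$.** Lift $g$ to $h+a$ with $z=\rho$. Both parts are bounded by $O(1)$. For each $c$, Lemma 4.2 and (4.2) give $\|(K-1)a(\cdot,c)\|_\nu=O(\varepsilon^{1/4})$. By (F1), $a(\cdot,c)$ is close to its $\mu$-mean $\bar a_c$. Thus
$$g\approx h+\bar a_\sigma,\qquad\textstyle\sum_c\bar a_c=0 .$$

We claim that every color has $\mu$-measure $\approx1/k$, and that
$$\mathbb E_\mu[\langle h,b\rangle\mid\sigma=c]\approx0,\qquad\mathbb E_\mu[\langle h,b\rangle\langle h,b'\rangle\mid\sigma=c]\approx\mathbb E_\mu[\langle h,b\rangle\langle h,b'\rangle]\tag{4.4}$$
for all colors $c$ and unit vectors $b,b'$.

To see this, let $\psi=A(\zeta\mathbf 1_Q)$ and $h_Q=\rho^{-1}A(\zeta\mathbf 1_Qg)$. By Lemma 4.3, $\psi-\mathbf 1_Q$ is small in $L^2(\nu)$. So is $h_Q-\mathbf 1_Qh$, whose norm at each vertex is $O(|\psi-\mathbf 1_Q|+\varepsilon)$. If $x$ and $x'$ are each of the form $\psi$ or $\langle h_Q,b\rangle$, then Lemma 4.1(c) gives $\langle x,\zeta_cx'\rangle_\pi=\langle x,x'\rangle_\pi\pm O(\varepsilon/p)$. So the moments of order zero, one and two of $h$ on $Q$ are nearly the same in every color class. Finally, $\mathbb E_\mu h\approx\mathbb E_\mu g\approx0$ by (F2). This proves the claim.

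For $u\in U$ and $c\ne\sigma_u$, constraint 1 gives
$$\langle g_u,A(\zeta_cg)(u)\rangle=\rho A\zeta_c(u)=\rho d_u/w_u\pm O(\varepsilon).$$
Let $c,c',c''$ be distinct colors, and let $b=\bar a_c-\bar a_{c'}$. Subtracting the identities for $c$ and $c'$ shows that $\langle g,b\rangle\approx0$ on the class $c''$. On this class, therefore, $\langle h,b\rangle\approx-\langle\bar a_{c''},b\rangle$. By (4.4), the constant $\langle\bar a_{c''},b\rangle$ is small, and $\langle h,b\rangle\approx0$ on all of $Q$.

Since the $\bar a_c$ sum to zero, we conclude that $\langle h,\bar a_c\rangle\approx0$, and that $\langle\bar a_c,\bar a_{c'}\rangle\approx s\,(k\mathbf 1[c=c']-1)$ for some number $s$.

Let $\mathcal Y$ be the space of functions $y:[k]\to\mathbb R$ with mean zero. View $X$ as the operator $Xx(u)=\mathbb E_{v\sim\mu}X(u,v)x(v)$, which has trace $1$. For a unit $y\in\mathcal Y$ we have shown
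$$X(y\circ\sigma)\approx\Big\langle g,\tfrac1k\sum_cy_c\bar a_c\Big\rangle\approx s\,(y\circ\sigma).$$
Also $X^0(u,v)=\frac1{k-1}\sum_iy_i(\sigma_u)y_i(\sigma_v)$ for an orthonormal basis $(y_i)$ of $\mathcal Y$. So (4.3) gives $s\ge0.9/\lambda$.

**Step 4: rounding.** Let $\mathcal S$ be the span of the eigenfunctions of $X$ with eigenvalue at least $1/(2\lambda)$. Then $\dim\mathcal S\le2\lambda$. Every unit $x\in\mathcal S$ equals $\langle g,b\rangle$ for some $b$ with $\|b\|\le\sqrt{2\lambda}$, and so is bounded by $\sqrt{2\lambda}$.

By Step 3 there is an isometric copy of $\mathcal Y$ in $\mathcal S$, in which a unit $y$ is represented by a function $\approx y\circ\sigma$. Write $\mathcal S=\mathcal Y\oplus\mathcal S'$ orthogonally. A unit $x\in\mathcal S'$ satisfies $x\approx\langle h,b\rangle+\langle\bar a_\sigma,b\rangle$. The second term is small, by (4.4) and orthogonality to $\mathcal Y$. Hence, by (4.4),
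$$\mathbb E_\mu[xx'y]\approx0\quad\text{and}\quad\mathbb E_\mu[xyy']\approx0\qquad\text{for unit }x,x'\in\mathcal S'\text{ and }y,y'\in\mathcal Y .$$

The algorithm draws a standard Gaussian $x\in\mathcal S$. It diagonalizes the operator $N_x$ that multiplies by $x$ and then projects onto $\mathcal S$. For each eigenfunction it records the set where it is positive and the set where it is negative.

Write $x=y+x'$, with $y\in\mathcal Y$ and $x'\in\mathcal S'$ independent. With probability $1-o(1)$ we have $\|x\|\le\lambda$. In that case $N_x$ is, up to a small error, block diagonal with two blocks:

- multiplication by $y$ followed by projection, acting on $\mathcal Y$ with the uniform measure on $[k]$;
- a block on $\mathcal S'$ that depends only on $x'$.

Fix a color $c$ and let $\xi=k\mathbf 1_c-1$. For $y=\xi$, the first block has the simple top eigenvalue $k-2$, with eigenvector $\xi$, and its other eigenvalues equal $-1$. With constant probability, $\|y\|\in[1,2]$ and the direction of $y$ is within a small enough constant of that of $\xi$. Then the top eigenvalue is $\Omega(1)$ and has gap $\Omega(1)$ within its block. Its eigenvector is $\Omega(1)$ at $c$ and $-\Omega(1)$ at the other colors.

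This eigenvalue is proportional to $\|y\|$, which has bounded density given $x'$ and the direction of $y$. So with conditional probability $1-o(1)$ it is at distance at least $\lambda^{-2}$ from all eigenvalues of the second block. By the Davis–Kahan theorem, $N_x$ then has an eigenfunction within a small distance of this eigenvector. One of the recorded sets is therefore the color class $c$, up to small measure.

Repeat $\ln^2n$ times. For each $k$-tuple of recorded sets, output the coloring that gives each vertex the index of the first set containing it, or color $1$ if there is none. ∎

## 5 Application to weak expanders

We now prove a more general form of Theorem 1.3. Volumes are $d_v+D$, as before.

**Theorem 5.1.** *There are a constant $C_2$ and a randomized polynomial-time algorithm with the following guarantee. Let $e^{C_0\sqrt{\ln n}}\le\lambda\le n$ and $D\ge\lambda^{C_2}$, and let $\sigma$ be $\lambda^{-C_2}$-biased. Let $P$ be a fixed $(1/\lambda)$-expander of $G$ with $\sum_{v\in P}d_v\ge\Phi/\lambda$. Given $\hat G$, $\lambda$ and $D$, the algorithm outputs a list of partial colorings. W.h.p. one of them equals $\sigma$ on all of $\operatorname{cl}(P)$.*

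*Proof.* Put $\phi=1/\lambda$, $\phi_1=\phi^{100}$ and $\theta=\phi_1^2$. Let $\phi_0$ be a sufficiently large constant power of $\theta$, so that each quantity called small below is at most $\theta^{10}$. Put $p=\phi_0$, $\varepsilon=p^{100}$ and $D_0=\varepsilon^{-10}$. Take $C_2$ so large that $\lambda^{C_2}\ge D_0^2$. The hypothesis on $P$ implies $|V|\ge\phi D$, so Section 4 applies.

> **Algorithm 1: Decoder**
> 1. Sample $U_0$ from $V$, and then $U_1$ from $V\setminus U_0$, each at rate $p$. Partition $\hat G[U_0]$ into $\phi_0$-expanders.
> 2. For each piece $Q$ with $\nu(Q)\ge\phi/2$, and each coloring $\tau$ of $Q$ listed by Lemma 4.5:
>    - (a) Give each $v\in U_1$ the color $\tau_v$ that is least frequent among its $\hat G$-neighbors in $Q$, breaking ties in a fixed order.
>    - (b) Let $K$ be the walk on $\hat G[U_1]$. Let $x_0(v)$ be the probability that one step from $v$ traverses a $\tau$-monochromatic edge. Flag $v$ if $(x_0+Kx_0+K^2x_0)(v)\ge\theta^4$.
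>    - (c) Partition the unflagged vertices into $\phi_1$-expanders, using the volumes of $\hat G[U_1]$.
>    - (d) For each piece $Z$, output the result of forcing in $\hat G$ from $\tau|_Z$.

**A nearly correct coloring.** Apply Lemma 4.3 to the partition of $U_0$, and then Lemma 3.1(ii) to $P$. We obtain a piece $Q$ such that $Q^*=\{\ell^*=Q\}$ contains all of $P$ except a set of small measure. Only a small fraction of $\Phi$ edges leave $Q^*$, and $\nu(Q)\ge\phi/2$. Let $\tau$ be the good coloring of Lemma 4.5, and let $W\subseteq Q$ be the set where it is correct. Then $A(\zeta\mathbf 1_W)-\mathbf 1_{Q^*}$ is small in $L^2(\pi)$.

For $v\notin U_0$, let $r_v(c)$ be the color that step 2(a) would assign to $v$ if $\sigma_v$ were $c$. Let $Y$ be the set of $v$ for which $r_v$ is not the identity.

Suppose $A(\zeta\mathbf 1_W)(v)\ge1-1/(4k)$. By Lemma 4.1(a), $v$ has at least $(\frac34-o(1))pw_v/k$ neighbors of each color in $W$. It has at most $(\frac14+o(1))pw_v/k$ neighbors in $U_0\setminus W$. Hence $v\notin Y$. It follows that $\pi(Y\cap Q^*)$ is small.

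Condition on $U_0$, its colors, and the coins of Lemma 4.5. This fixes $Y$ and $Q^*$, and leaves the other colors $\varepsilon$-biased. Deleting $U_0$ removes $O(p)\Phi$ volume, and $O(p)w_v$ edges at each vertex $v$. From now on $A,K,\zeta,\pi,\nu$ refer to the host $G-U_0$ and the sample $U_1$.

**A large unflagged piece.** A monochromatic edge in $U_1$ has an endpoint in $Y$. So a walk from $Q^*$ that traverses one must either leave $Q^*$ or visit $Y\cap Q^*$. By Lemma 4.1 and $\nu K\le\nu$, this has small probability for walks of at most three steps. By Markov's inequality, the flagged vertices of $Q^*$ have small measure.

Label each unflagged vertex of $Q^*\cap U_1$ by its piece, and label the rest of $U_1$ by $*$. This labeling cuts at most $\phi_1^{1/3}\hat\Phi$ edges. Apply Lemma 4.3, extend the resulting labeling arbitrarily to $U_0$, and apply Lemma 3.1(ii) to $P$. One label then covers all of $P$ except measure $O(\phi^7)$.

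This label is not $*$. Indeed, all but a small fraction of the edges at $P$ end in $Q^*$, so the $*$-coordinate of $h$ is small on average over $P$. We therefore obtain a piece $Z$ with two properties:

- $\nu(Z\setminus Y)\ge\phi/2$;
- $A(\zeta\mathbf 1_Z)\ge1-1/(4k)$ on all of $P\setminus U_0$ except measure $O(\phi^7)$.

**The piece $Z$ has no errors.** Call $v\in U_1$ *wrong* if $\tau_v\ne\sigma_v$. Wrong vertices lie in $Y$. Define the fixed function $b=\mathbf 1_Y\cdot A\mathbf 1_{Y^c}$. Lemma 4.1(a) gives the following three bounds, each up to an additive $O(\varepsilon)$.

1. *If $v$ is wrong, then $x_0(v)\ge b(v)/k$.* Its neighbors in $U_1\setminus Y$ with planted color $\tau_v$ are joined to it by monochromatic edges.

2. *If $v$ is wrong, then $(x_0+Kx_0)(v)\ge Ab(v)/k^2$.* Consider a neighbor $u\in U_1$ with $\sigma_u=\tau_v$. Either $uv$ is monochromatic, or $u$ is wrong and bound 1 applies to $u$.

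3. *For every $v\in U_1$, $K^2x_0(v)\ge A^2b(v)/k^3$.* For $u\in Y$, fix a color $j(u)$ with $r_u(j(u))\ne j(u)$. By bound 1, every $u'\in U_1$ of color $c$ has $Kx_0(u')\ge A(b\,\mathbf 1[j\ne c])(u')/k^2$. Average this over the neighbors $u'$ of $v$. Since $k\ge3$, for each $u$ there is a color $c\notin\{\sigma_v,j(u)\}$.

Let $S=\{v\in Y:\ b(v)\le\theta,\ Ab(v)\le\theta^2\}$, which is a fixed set. By bounds 1 and 2, every wrong unflagged vertex lies in $S$. If $v\in S\cap U_1$ is unflagged, bound 3 gives
$$A\mathbf 1_{S^c}(v)\le b(v)+Ab(v)/\theta+A^2b(v)/\theta^2\le3\theta .$$
By Lemma 4.1(a), it follows that $e(Z\cap S,Z\setminus S)\le4\theta\operatorname{vol}(Z\cap S)$. But $\operatorname{vol}(Z\setminus S)\ge(\phi/2)\operatorname{vol}(Z)$, so (3.1) bounds the same quantity below by $(\phi_1\phi/2)\operatorname{vol}(Z\cap S)$. Hence $Z\cap S=\emptyset$, and $\tau=\sigma$ on $Z$.

**Forcing.** Let $U_2=V\setminus(U_0\cup U_1)$, and let $B=\{v\in U_2:A(\zeta\mathbf 1_Z)(v)\ge1-1/(4k)\}$. Every vertex of $B$ has $G$-neighbors of every color in $Z$, so it is forced. The set $B$ is independent of the colors on $U_2$. By Lemma 3.2, forcing therefore colors the closure $\bar B$ of $B$ in $G[U_2]$.

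By (3.1), each $v\in P$ has at least $\frac\phi2\operatorname{vol}(v)$ neighbors in $P$. In particular, $S'=(P\cap U_2)\setminus\bar B$ has volume $O(\phi^6)\Phi\le\operatorname{vol}(P)/2$. Each $v\in S'$ has at most $\ln^2n+O(p)\operatorname{vol}(v)<\frac\phi2\operatorname{vol}(v)$ neighbors in $P\setminus S'$. So (3.1) shows that $S'$ is empty.

Thus forcing colors $P\cap U_2$, a set that is independent of $\sigma$. Every vertex of $P$ has at least $\ln^2n$ neighbors in this set, so its closure is $\operatorname{cl}(P)$. A second application of Lemma 3.2 completes the proof. ∎

*Proof of Theorem 1.3.* Take $\gamma=1/(2C_2)$, $D=d$, $\lambda=2d^\gamma$ and $C=C_0/\gamma$. Since $\operatorname{vol}(v)\le2d_v$, the set $P=V$ satisfies the hypotheses of Theorem 5.1. The algorithm tries every value of $d$ and returns any proper $k$-coloring that it finds. ∎

*Proof of Corollary 1.4.* Let $\omega$ be the measure of the cap $\{y:\langle x,y\rangle\le-1/2\}$. W.h.p. all degrees are $(1\pm o(1))\omega n$. By Theorem 1.3, it suffices to show that the spectral gap is $\Omega(1)$.

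Let $\mathcal T$ be the operator that averages a function over the cap of $x$. Given $x$ and $x'$, couple their caps by the rotation in the plane of $x,x'$ that takes $x$ to $x'$. This rotation moves $y$ by $\|x-x'\|\,\|\Pi y\|$, where $\Pi$ is the projection onto that plane.

For $m\ge3$, the variable $t=|\langle x,y\rangle|$ has a nonincreasing density on $[1/2,1]$. So $\mathbb Et^2\le7/12$, and
$$\mathbb E\|\Pi y\|^2=\mathbb E\Big[t^2+\frac{1-t^2}{m-1}\Big]\le\frac{19}{24}<0.81 .$$
Hence $\mathcal T$ multiplies Lipschitz constants by at most $0.9$. Its eigenfunctions are spherical harmonics, so its restriction $\mathcal T_0$ to mean-zero functions has norm at most $0.9$.

Split the points into halves $I$ and $J$, and put $f_x(y)=\mathbf 1[x\sim y]/\omega-1$. Then $\|f_x\|^2\le1/\omega$ and $\mathbb E_x\,f_x\otimes f_x=\mathcal T_0^2$. Apply Lemma A.2, taking for $\Sigma$ the operator $\mathcal T_0^2$ plus $0.81$ times the projection onto the constants. W.h.p. $\frac1{|I|}\sum_{x\in I}f_x\otimes f_x$ has norm at most $0.82$.

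Condition on $I$, and put $b_y=(f_x(y))_{x\in I}/\sqrt{|I|}$. The matrix $\mathbb E_y\,b_yb_y^{\top}$ has the same norm as the operator above. Replace $b_y$ by zero if $y$ has more than $2\omega|I|$ neighbors in $I$; w.h.p. this affects no $y\in J$. Now $\|b_y\|^2\le3/\omega$, and Lemma A.2 gives $\big\|\frac1{|J|}\sum_{y\in J}b_yb_y^\top\big\|\le0.83$.

So the biadjacency matrix between $I$ and $J$ is within $0.92\,\omega\sqrt{|I||J|}$, in operator norm, of a rank-one matrix. The degrees of this bipartite subgraph are $(1\pm o(1))\omega n/2$, so its spectral gap is at least $0.07$. It retains about half of every degree of $G$, so the gap of $G$ is at least $0.03$. ∎

## 6 Application to arbitrary hosts

We prove Theorem 1.2 with the parameters
$$\ln\lambda=(\ln n)^{2/3}(\ln\ln n)^{1/3},\qquad p=\phi=1/\lambda,\qquad L=\lceil50\ln n/\ln\lambda\rceil,$$
$$\varepsilon_{\max}=\lambda^{-100C_2},\qquad\varepsilon_0=\varepsilon_{\max}(\ln n)^{-4L^2},\qquad D_0=\varepsilon_0^{-10},\qquad D=D_0^2 .$$
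Since $L^2\ln\ln n=O(\ln\lambda)$, we have $D=\lambda^{O(1)}$. The next lemma describes one round of the algorithm.

**Lemma 6.1.** *Let $\sigma$ be $\varepsilon$-biased, with $\varepsilon_0\le\varepsilon\le\varepsilon_{\max}$. There is a polynomial-time procedure that, given $\hat G$, spends each vertex with probability at most $2p$, independently of $\sigma$. It gives every other vertex a tag, which is "retired", "none", or a label, and it declares some labels large. W.h.p.:*

*(i) Retired vertices have $G$-degree at most $4D/\phi$. At most $2\phi\Phi/D$ tagged vertices are not retired.*

*(ii) At most $\phi^{1/13}\Phi$ edges of $G$ join two tagged, non-retired vertices that do not share a label.*

*(iii) The class of each label that is not large has $\pi$-measure at most $\phi^{1/13}$.*

*(iv) The procedure finds a proper $k$-coloring in $\hat G$ of the class of each large label.*

*(v) Given the samples, the colors of the spent vertices, and the tags, the remaining colors are $(\varepsilon\ln^4n)$-biased. The large labels are determined by this same information.*

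*Proof.* If $|V|<D$, retire every vertex. Otherwise sample $U_0$ from $V$ and $U_1$ from $V\setminus U_0$, each at rate $p$. These are the spent vertices. Partition $\hat G[U_0]$ into $\phi$-expanders $Q_j$. The indices $j$ are the labels, and $j$ is large if $\nu(Q_j)\ge\phi$. Let $f,h,\ell^*,f^*$ be as in Lemma 4.3, with $\eta=\phi^{1/3}$.

Let $K_0$ and $K_1$ be the operators that average over $\hat G$-neighbors in $U_0$ and in $U_1$. Put $t=\lceil\log_2(1/\varepsilon)\rceil$ and $D'=p\kappa D/\phi$. An unspent vertex $v$ scores the tags as follows:

- label $j$ has score $(K_1^tK_0f_j)(v)$;
- "none" has score $1/2$;
- "retired" has score $2D'/(\hat d_v+D')$, where $\hat d_v$ is counted in $U_0$.

The vertex picks a tag with probability proportional to $\exp(\text{score}\cdot\ln^2n)$. W.h.p. every vertex picks a tag whose score is within $0.01$ of its best score. Note that the label scores of a vertex sum to at most $1$.

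*Proof of (v).* Condition on $U_0$ and its colors. Then $F=\mathbf KR^*f$ is a fixed function, and $K_0f_j(v)=F_j(v,\sigma_v)\pm O(\varepsilon)$. Let $A_1$ be the walk on $G-U_0$, and let $\mathbf K_1=A_1\otimes M$. Apply Lemma 4.1(a) to the fixed functions $(\mathbf K_1^iF_j)(\cdot,c)$ for $i<t$. Since $K_1$ does not increase sup norms, induction shows that the score of $j$ is
$$(\mathbf K_1^tF_j)(v,\sigma_v)\pm O(t\varepsilon)=(A_1^th_j)(v)\pm O(t\varepsilon).$$
The equality holds because $M^t$ is within $O(2^{-t})$ of averaging over the colors. Likewise, the score of "retired" is $2/(1+\phi d_v/D)\pm O(\varepsilon)$.

These estimates are events about the spent vertices only, and they hold for every possible value of $\sigma_v$. So changing $\sigma_v$ changes the probability of each tag of $v$ by a factor $1\pm O(\varepsilon\ln^3n)$. Given the samples and their colors, the tag of $v$ depends only on $\sigma_v$ and on private coins. Bayes' rule now gives (v).

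*Proof of (i).* A retired vertex gives "retired" a score of at least $0.49$, so $d_v\le4D/\phi$. Any other tagged vertex gives it a score of at most $1.01$, so $d_v\ge D/(2\phi)$. There are at most $2\phi\Phi/D$ vertices of such degree.

*Proof of (ii) and (iii).* Deleting $U_0$ changes each step of the walk by $O(p)$ in total variation. So the score of $j$ is $A^th_j(v)\pm O(tp)$. Lemma 4.3 gives $\|A^th-f^*\|_\pi=O(t\phi^{1/12})$. Hence, outside a set of measure $\phi^{1/12}$, the label $\ell^*(v)$ has score at least $0.8$, and $v$ either takes this label or retires. Now apply parts (ii) and (iii) of Lemma 4.3.

*Proof of (iv).* For the analysis, fix in advance a partition of $G$ into $\phi^{20}$-expanders that cuts at most $\phi^9\Phi$ edges. By Lemma 4.1, it cuts $O(\phi^9)\hat\Phi$ edges of $\hat G[U_0]$.

Let $j$ be large. By Lemma 3.1(ii), one part $P$ contains all but $O(\phi^8)\hat\Phi$ of the volume of $Q_j$. By Lemma 4.1(b), $\pi(P)\ge\phi/2$. Run Theorem 5.1 on $\hat G$, with $\lambda^{20}$ in place of $\lambda$. W.h.p. its list contains $\sigma$ on $\operatorname{cl}(P)$, for every such part $P$.

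Each vertex of $Q_j\setminus\operatorname{cl}(P)$ has fewer than $\ln^2n$ neighbors in $\operatorname{cl}(P)$, while its volume is at least $p\kappa D$. So (3.1) shows that $Q_j\subseteq\operatorname{cl}(P)$.

From outside $\operatorname{cl}(P)$, a step of $K_0$ or $K_1$ enters $\operatorname{cl}(P)$ with probability at most $\ln^2n/(p\kappa D_0)$. So every $v\notin\operatorname{cl}(P)$ gives $j$ a score $o(1)$, and the class of $j$ lies in $\operatorname{cl}(P)$. The procedure takes any listed coloring that is defined and proper on this class. ∎

*Proof of Theorem 1.2.* We first describe one run, which colors all vertices that it does not spend. Spent vertices are deleted immediately. Each subgraph of $G$ below is specified by tags, so the algorithm knows which edges of $\hat G$ belong to it.

> **Algorithm 2: One run**
>
> Set $G_1=G$. For each generation $i=1,\dots,L$:
> 1. Set $\mathcal H=\{G_i\}$.
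> 2. For $L$ rounds, apply Lemma 6.1 to every $H\in\mathcal H$, and treat each remaining edge of $H$ as follows.
>    - If it has a retired endpoint, *orient* it away from one such endpoint.
>    - If it lies inside a large class, it is *settled* by the coloring of that class.
>    - If it lies inside another class, keep it. The subgraphs of $H$ induced by these classes make up the next $\mathcal H$.
>    - Otherwise *postpone* it.
> 3. Let $G_{i+1}$ consist of the postponed edges, on the unspent vertices of $G_i$ that did not retire in the first round of step 2.

**The lemma applies in every round.** Condition on the samples, the spent colors and the tags of all earlier rounds. This determines the current graphs $H$, which are vertex-disjoint. The colorings found in part (iv) do not influence later rounds, so we do not condition on them. By part (v), after $r\le L^2$ rounds the unspent colors are $\varepsilon_0(\ln n)^{4r}$-biased, and this bias is at most $\varepsilon_{\max}$.

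**Every edge is handled.** Write $\Phi(H)$ for the total volume of $H$, computed with its own degrees. By (i) and (iii), each graph that replaces $H$ has volume at most
$$(\phi^{1/13}+2\phi)\Phi(H)\le\phi^{1/14}\Phi(H).$$
The graphs of one round have total volume at most $\Phi(G_i)$. So by (i) and (ii),
$$\Phi(G_{i+1})\le(2L\phi^{1/13}+2\phi)\Phi(G_i)\le\phi^{1/14}\Phi(G_i).$$
We have $\Phi(G)\le2n^2$ and $\phi^{L/14}<n^{-3}$. Hence $\mathcal H$ is empty at the end of each generation, and $G_{L+1}$ is empty. Every edge between unspent vertices is therefore oriented or settled.

**The number of colors.** In each generation a vertex retires at most once. So the oriented edges have out-degree at most $4LD/\phi$, and the greedy algorithm colors them properly with $8LD/\phi+1$ colors. In each generation a vertex also belongs to at most one large class. So one $k$-coloring per generation is proper on all edges of $\hat G$ settled in that generation. The product of these $L+1$ colorings is proper on the unspent vertices, and it uses
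$$k^L(8LD/\phi+1)=\lambda^{O(1)}$$
colors.

A vertex is spent in a run with probability at most $2pL^2\le1/2$. Perform $\ln^2n$ runs, with independent coins and disjoint palettes. W.h.p. every run succeeds and every vertex is unspent in some run. Give each vertex its color from the first such run. ∎

## A Concentration inequalities

Besides the scalar Hoeffding and Chernoff bounds, we use two results from [Tro15].

**Lemma A.1 (Matrix Bernstein; Theorem 6.1.1).** *Let $S_i$ be independent, mean-zero, symmetric $N\times N$ matrices with $\|S_i\|\le B$ and $\|\sum_i\mathbb ES_i^2\|\le W$. Then*
$$\Pr\Big[\big\|\textstyle\sum_iS_i\big\|\ge t\Big]\le2N\exp\Big(-\frac{t^2}{2W+2Bt/3}\Big).$$

**Lemma A.2 (Matrix Chernoff with intrinsic dimension; Theorem 7.2.1).** *Let $S_i$ be independent positive semidefinite matrices with $\|S_i\|\le B$ and $\sum_i\mathbb ES_i\preceq\Sigma$. For $\delta\ge B/\|\Sigma\|$,*
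$$\Pr\Big[\big\|\textstyle\sum_iS_i\big\|\ge(1+\delta)\|\Sigma\|\Big]\le\frac{2\operatorname{tr}\Sigma}{\|\Sigma\|}\Big(\frac{e^\delta}{(1+\delta)^{1+\delta}}\Big)^{\|\Sigma\|/B}.$$

The second bound does not involve the dimension. It therefore extends, by finite-dimensional projection, to the finite-rank operators in the proof of Corollary 1.4.
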